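\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{hypothesis}{Negative-Spike Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Prediction is Quadratically Easier than Variable Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $y=Bx^*+\xi$, where $x^*\in\R^p$ is $k$-sparse, $\xi$ is standard Gaussian noise, and the correlation matrix of the columns of $B$ has smallest eigenvalue $1/\kappa$. Exhaustive search predicts $Bx^*$ with squared error $O(k\log p)$. The LASSO guarantees $O(\kappa k\log p)$, and the factor $\kappa$ is known to be necessary for efficient algorithms that select only $k$ variables.

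We show that the factor $\kappa$ is not necessary for prediction. A linear program achieves error $O(\sqrt\kappa\,k\log p)$, and for every integer $g\ge2$ a polynomial-time algorithm that selects $gk$ variables achieves
\[O\big((\sqrt\kappa+\kappa/g)\,k\log p\big).\]
Neither term can be improved. The second is optimal up to a constant factor unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The exponent $1/2$ in the first is optimal, even for dense estimators, assuming the hardness of negatively spiked sparse PCA. The algorithm extends to matrices with fewer rows than columns. For Gaussian covariates with known covariance it reduces the dependence of the sample complexity from $\kappa$ to $\sqrt\kappa$.
\end{abstract}

\section{Introduction}

Suppose that a response vector is a noisy linear combination of $k$ of the $p$ columns of a matrix $B$. An algorithm that tries every set of $k$ columns can remove almost all of the noise, however strongly the columns are correlated. Efficient algorithms lose accuracy as the columns become collinear. How much of this loss is the price of polynomial time? And how much of it can be recovered by using {\em more than $k$} columns?

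Foster, Karloff, and Thaler \cite{FKT} posed the second question and proved that it has a negative answer for unrestricted matrices: using nearly polynomially more columns does not help. In this paper we answer both questions in terms of the conditioning of $B$.

For a matrix with linearly independent columns, rescale the columns to have unit length and let
\[\kappa(B)=1/\lambda_{\min}(B^TB).\]
This one-sided condition number is the parameter in Natarajan's analysis of forward stepwise selection \cite{Nat}. We study the following version of the {\sc Noisy Sparse Regression} problem of \cite{FKT}.
\begin{itemize}
\item Given: a real $m\times p$ matrix $B$ with $p\ge2$, an integer $k\ge1$, and $y=Bx^*+\xi$. The vector $x^*$ is unknown and has at most $k$ nonzeros, and $\xi\sim N(0,I_m)$.
\item Goal: output $\hat x$ for which the {\em error} $\|B(\hat x-x^*)\|^2$ is small.
\end{itemize}
An algorithm {\em achieves error $h$} if, for every admissible $B$ and $x^*$, its error is at most $h$ with probability at least $0.9$. It {\em uses $gk$ variables} if $\|\hat x\|_0\le gk$. An algorithm whose expected error is $h$ achieves error $10h$, so our lower bounds apply to expected error as well. We ignore rounding, and assume that Gaussians can be sampled, and linear and convex quadratic programs solved, exactly.

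Exhaustive search has error $O(k\log p)$ \cite{FG}. The LASSO and the Dantzig selector have error $O(\kappa k\log p)$ \cite{CT,BRT}, and the appendix shows that they do lose the factor $\kappa$. We begin with the simplest case of our algorithm, which already contains the main idea.

\begin{theorem}\label{thm:warm}
Let $\kappa=\kappa(B)$, $0<\delta<1$, and $\tau=\sqrt{2\ln(4p/\delta)}$. There is a polynomial-time algorithm whose error is at most $8\tau^2k\sqrt\kappa$ with probability at least $1-\delta$.
\end{theorem}
\begin{proof}
Scale the columns to unit length, and let $\tilde x=(B^TB)^{-1}B^Ty$ be the least-squares estimate. Output a solution $\hat x$ of
\begin{equation}\label{eq:lp1}
\text{minimize }\|x\|_1\quad\text{subject to}\quad \|B^T(y-Bx)\|_\infty\le\tau,\quad \|x-\tilde x\|_\infty\le\tau\sqrt\kappa .
\end{equation}
The program is feasible, since $\tilde x$ satisfies both constraints. The coordinates of $B^T\xi$ and of $(\tilde x-x^*)/\sqrt\kappa$ are centered Gaussians of variance at most 1. With probability at least $1-4pe^{-\tau^2/2}=1-\delta$, all $2p$ of them are at most $\tau$ in absolute value, and then $x^*$ is feasible too.

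Assume this, and let $v=\hat x-x^*$ and $S=\operatorname{supp}(x^*)$. Subtracting the constraints for the two vectors gives $\|B^TBv\|_\infty\le2\tau$ and $\|v\|_\infty\le2\tau\sqrt\kappa$. Since $\|\hat x\|_1\le\|x^*\|_1$, we have $\|v_{S^c}\|_1\le\|v_S\|_1$. Therefore $\|v\|_1\le4\tau k\sqrt\kappa$, and
\[\|Bv\|^2\le\|B^TBv\|_\infty\|v\|_1\le8\tau^2k\sqrt\kappa.\qedhere\]
\end{proof}

Without its second constraint, \eqref{eq:lp1} is the Dantzig selector. The first constraint alone detects an error in a coefficient only when it reaches about $\kappa$. The second detects it at about $\sqrt\kappa$, but alone it says little about prediction. The two must be imposed together.

Our general upper bound does not need $B$ to have independent columns. Write $B_i$ for the $i$th column, and let
\begin{equation}\label{eq:d}
d_i=\min\Big\{\Big\|B_i-\sum_{j\ne i}c_jB_j\Big\|\ :\ \sum_{j\ne i}|c_j|\le4k\Big\}.
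\end{equation}
Thus $1/d_i^2$ is a restricted version of the classical variance inflation factor of variable $i$. For unit columns it is at most $\kappa(B)$, and it can be bounded when $m\ll p$. Only the factors of the {\em relevant} variables enter the error, and only through their square roots.

\begin{theorem}\label{thm:general}
Let $B$ be any matrix whose columns have length at most 1. Let $\tau$ be as in Theorem \ref{thm:warm}, and let
\[V=\sum_{i\in\operatorname{supp}(x^*)}1/d_i .\]
There is a polynomial-time algorithm whose error is at most $16\tau^2V$ with probability at least $1-\delta$. For every integer $g\ge2$ there is one that uses $gk$ variables and, with the same probability, has error at most
\[32\tau^2\Big(V+\frac{V^2}{(g-1)k}\Big).\]
\end{theorem}

For example, if $\|Bv\|\ge\gamma\|v\|-\frac{\gamma}{10k}\|v\|_1$ for all $v$, then every $d_i\ge\gamma/2$. The error is then $O(k\log p/\gamma)$, where the usual bound for the LASSO is $O(k\log p/\gamma^2)$.

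In terms of $\kappa$, the tradeoff between variables and expected error is as follows.

\begin{theorem}\label{thm:tradeoff}
For every integer $g\ge2$ there is a polynomial-time algorithm that uses $gk$ variables and has expected error $O\big((\sqrt\kappa+\kappa/g)\,k\log p\big)$, where $\kappa=\kappa(B)$. The implied constant is absolute.
\end{theorem}

Both terms are necessary. The second is a consequence of NP-hardness.

\begin{theorem}\label{thm:np}
Assume that $\mathrm{NP}\not\subseteq\mathrm{BPP}$, and fix any $g\ge1$ and $\kappa\ge3$. No randomized polynomial-time algorithm that uses $gk$ variables achieves error $10^{-4}(\kappa/g)\,k\ln p$ on all matrices with $\kappa(B)\le\kappa$.
\end{theorem}

For $2\le g\le\sqrt\kappa$, then, the best error attainable in polynomial time is $\Theta((\kappa/g)\,k\log p)$. Multiplying the number of variables by $g$ divides the error by $g$, and by no more.

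To show that the gain stops at $g=\sqrt\kappa$ we use an average-case assumption. It is of the kind used in \cite{BDT,KKMR24}, where it is supported by low-degree lower bounds. Let $\ell$ be an integer, $d=\ell^3$, and $n=\lceil\ell^{2-\eta}\rceil$. In the {\em null} case, $Z$ is an $n\times d$ matrix of independent standard Gaussians. In the {\em planted} case, $u\in\{0,\pm1\}^d$ is a uniformly random vector with $\ell+1$ nonzeros, and the rows of $Z$ are drawn independently from
\[N\big(0,(I+uu^T)^{-1}\big)=N\Big(0,\ I-\frac{uu^T}{\ell+2}\Big).\]

\begin{hypothesis}
For every constant $\eta\in(0,1)$, there is no randomized polynomial-time algorithm that, for all large $\ell$, accepts a planted $Z$ with probability at least $2/3$ and a null $Z$ with probability at most $1/3$.
\end{hypothesis}

\begin{theorem}\label{thm:sqrt}
Assume the Negative-Spike Hypothesis, and fix $\eps\in(0,1/2)$ and $C\ge1$. No randomized polynomial-time algorithm, whatever the number of variables it uses, achieves error $k\kappa^{1/2-\eps}(\ln p)^C$ for all $\kappa$ and all matrices with $\kappa(B)\le\kappa$. This remains true on inputs with $k\ge\kappa^C$.
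\end{theorem}

Finally, we consider the version of the problem in which the rows of $B$ are drawn from a Gaussian distribution and the goal is to use few of them. When the covariance is known, Theorem \ref{thm:random} in Section \ref{sec:random} shows that $O(k\sqrt\kappa\log p)$ rows suffice, up to a logarithmic factor that depends on the desired accuracy.

\paragraph{Importance and Prior Work.}
Collinearity is the main reason that efficient methods for sparse regression fall short of exhaustive search. The closest earlier work is that of Zhang, Wainwright, and Jordan \cite{ZWJ14}. Assuming $\mathrm{NP}\not\subseteq\mathrm{P/poly}$, they construct matrices with restricted eigenvalue constant $\gamma$ on which every efficient estimator using $k$ variables has error $\Omega(k^{1-\delta}\log p/\gamma^2)$. They leave open what happens for estimators that use more variables. Their later paper \cite{ZWJ17} proves lower bounds for dense estimators that minimize least squares plus a coordinate-separable penalty. These results suggested that the factor $1/\gamma^2$, our $\kappa$, is the price of polynomial time. Theorems \ref{thm:warm} and \ref{thm:np} show that, for the parameter $\kappa$, it is the price of insisting on $O(k)$ variables. Theorem \ref{thm:np} also has the full factor $k\log p$, needs a weaker assumption, and allows any constant $g$. Its matrices have more rows than columns, unlike those of \cite{ZWJ14}.

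The lower bounds of \cite{FKT} allow very large $g$ but are not expressed in terms of conditioning. Axiotis and Sviridenko \cite{AS} study the deterministic problem of matching the best $k$-variable fit to a given $y$, and show that the number of variables needs to grow only linearly in the condition number. Lin, Mirrokni, and Woodruff \cite{LMW} show that this exponent is optimal under the Small-Set Expansion Hypothesis. Our results concern recovering $Bx^*$ rather than fitting $y$, and there the useful number of variables is only about $\sqrt\kappa\,k$. Better prediction guarantees are known when there are few outlying eigenvalues \cite{KKMR23} or when the support of $x^*$ is random \cite{CMS}. We make neither assumption.

Several of our tools are borrowed. Minimizing the $\ell_1$ norm subject to general linear tests of the residual, and the resulting $\ell_\infty$ bounds, are due to Juditsky and Nemirovski \cite{JN}, extending \cite{CT}. Residuals from regressing one column on the others are the basis of the debiased LASSO \cite{ZZ,GBRD}. The inequality $\|Bv\|^2\le\|B^TBv\|_\infty\|v\|_1$ underlies the ``slow rate'' of the LASSO. What is new on the algorithmic side, to our knowledge, is that using both families of tests at once halves the exponent of $\kappa$ in the prediction error. On the hardness side, the idea of concealing unknown responses in the noise comes from \cite{ZWJ14}, and that of regressing one coordinate of a negatively spiked sample on the rest comes from \cite{BDT,KKMR24}. Our addition is to duplicate columns, which allows much larger responses to be concealed and makes the bounds tight.

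Three limitations should be stated. First, Theorem \ref{thm:general} needs more than the usual restricted eigenvalue condition of order $k$. For Gaussian matrices its hypothesis holds from about $\kappa k^2\log p$ rows on, rather than $\kappa k\log p$. Second, our lower bounds concern the one-sided parameter $\kappa(B)$, and the hard matrices have a large top eigenvalue. Third, Theorem \ref{thm:sqrt} uses $\kappa$ polynomial in $p$ and $k$ at least about $\sqrt\kappa$. It does not exclude a bound such as $k^{10}\kappa^{1/10}\log p$.

\section{Proofs of Theorems \ref{thm:general} and \ref{thm:tradeoff}}

\subsection{Notation and Proof Outline}

We write $\|\cdot\|$ for the Euclidean norm, $S$ for the support of $x^*$, and $v_S$ for the restriction of $v$ to $S$. In this section every column of $B$ has length at most 1.

Let $r_i=B_i-\sum_{j\ne i}c_jB_j$ be the residual of a minimizer in \eqref{eq:d}, so that $\|r_i\|=d_i$. Computing $r_i$ is a convex quadratic program. The first step is to show that $r_i$ can take the place of the least-squares estimate of the $i$th coefficient.

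\begin{proposition}\label{prop:test}
If $d_i>0$, then every $v\in\R^p$ satisfies
\[|v_i|\le\frac{|\ip{r_i}{Bv}|}{d_i^2}+\frac{\|v\|_1}{4k}.\]
\end{proposition}

The second step is to convert a dense estimate to a sparse one. This is a standard greedy form of Maurey's sampling argument \cite{Pis}.

\begin{proposition}\label{prop:maurey}
Let $x\in\R^p$, let $s\ge1$ be an integer, and let $T$ be the $\ell_1$ norm of $x$ outside its $k$ largest coordinates in absolute value. One can compute, in time polynomial in $s$ and the input size, a vector $x'$ with $\|x'\|_0\le k+s$ and $\|B(x-x')\|^2\le T^2/s$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:general} assuming Propositions \ref{prop:test} and \ref{prop:maurey}]
We may assume that $V<\infty$. Let $\hat x$ minimize $\|x\|_1$ subject to
\begin{equation}\label{eq:lp2}
|\ip{B_i}{y-Bx}|\le\tau\quad\text{and}\quad|\ip{r_i}{y-Bx}|\le\tau d_i\qquad(1\le i\le p).
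\end{equation}
Any least-squares solution is feasible, because each $B_i$ and $r_i$ lies in the column space of $B$. The vector $x^*$ violates each of the $2p$ constraints with probability at most $2e^{-\tau^2/2}$, so it is feasible with probability at least $1-\delta$. Assume that it is, and let $v=\hat x-x^*$. Then
\[\|B^TBv\|_\infty\le2\tau,\qquad|\ip{r_i}{Bv}|\le2\tau d_i,\qquad\|v_{S^c}\|_1\le\|v_S\|_1 .\]
Summing Proposition \ref{prop:test} over $i\in S$ gives $\|v_S\|_1\le2\tau V+\|v\|_1/4$. Since $\|v\|_1\le2\|v_S\|_1$, it follows that $\|v\|_1\le8\tau V$. Hence
\[\|Bv\|^2\le\|B^TBv\|_\infty\|v\|_1\le16\tau^2V.\]

For the second statement, apply Proposition \ref{prop:maurey} to $\hat x$ with $s=(g-1)k$. (If $gk\ge p$, simply output $\hat x$.) We have $T\le\|\hat x_{S^c}\|_1=\|v_{S^c}\|_1\le4\tau V$. The error of the output is therefore at most $2\|Bv\|^2+2T^2/s\le32\tau^2(V+V^2/s)$.
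\end{proof}

\subsection{Proofs of Propositions \ref{prop:test} and \ref{prop:maurey}}

\begin{proof}[Proof of Proposition \ref{prop:test}]
Let $\mu=\max_{j\ne i}|\ip{r_i}{B_j}|$. By first-order optimality, the minimizer $c$ in \eqref{eq:d} maximizes the linear function $c'\mapsto\ip{r_i}{\sum_jc'_jB_j}$ over the $\ell_1$ ball of radius $4k$. Thus $\ip{r_i}{\sum_jc_jB_j}=4k\mu$, and so $\ip{r_i}{B_i}=d_i^2+4k\mu$. Expanding $\ip{r_i}{Bv}$ gives
\[(d_i^2+4k\mu)\,|v_i|\le|\ip{r_i}{Bv}|+\mu\|v\|_1 .\]
Now divide by $d_i^2+4k\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maurey}]
Let $t$ be $x$ with its $k$ largest coordinates set to zero. We may assume that $T=\|t\|_1>0$. Let $z$ equal $T\operatorname{sign}(t_j)e_j$ with probability $|t_j|/T$. Then $E[z]=t$ and $\|Bz\|\le T$, so for every fixed vector $w$,
\[E\|w+B(z-t)\|^2\le\|w\|^2+T^2 .\]
By trying the at most $p$ values of $z$ at each step, we can find $z_1,\dots,z_s$ with $\|\sum_lB(z_l-t)\|^2\le sT^2$. Output $x'=x-t+\frac1s\sum_lz_l$.
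\end{proof}

\subsection{Proof of Theorem \ref{thm:tradeoff}}

\begin{proof}
Scale the columns to unit length and solve \eqref{eq:lp1} with $\delta=p^{-4}$, so that $\tau^2=O(\log p)$. Then apply Proposition \ref{prop:maurey} with $s=(g-1)k\ge gk/2$, or skip this step if $gk\ge p$. Let $v=\hat x-x^*$. Since $T\le\|v\|_1$, the error is at most
\begin{equation}\label{eq:err}
2\|B^TBv\|_\infty\|v\|_1+2\|v\|_1^2/s .
\end{equation}
Let $W$ be the largest absolute value among the $2p$ Gaussians in the proof of Theorem \ref{thm:warm}. When $W\le\tau$, that proof bounds \eqref{eq:err} by $16\tau^2k\sqrt\kappa+32\tau^2k^2\kappa/s$, which is of the required order.

For any value of $W$, the constraints of \eqref{eq:lp1} give $\|B^TBv\|_\infty\le\tau+W$ and $\|v\|_1\le p\sqrt\kappa(\tau+W)$. When $W>\tau$, therefore, \eqref{eq:err} is at most $8W^2(p\sqrt\kappa+p^2\kappa/s)$. By the Cauchy--Schwarz inequality,
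\[E[W^2\mathbf 1_{W>\tau}]\le\sqrt{E[W^4]\cdot p^{-4}}=O(p^{-2}\log p).\]
So this case adds only $O((\sqrt\kappa+\kappa/s)\log p)$ to the expectation.
\end{proof}

\section{Proofs of Theorems \ref{thm:np} and \ref{thm:sqrt}}

\subsection{Preliminaries}

Both reductions start with a badly conditioned matrix and append an identity matrix to it, which bounds $\kappa$. The difficulty is that the responses in the new rows are noisy copies of the unknown solution. We conceal the solution by duplicating columns.

For a matrix $A$ with $p_0$ columns and an integer $R$, let $A^{(R)}$ be the matrix in which each column is repeated $R$ times. Put $p=Rp_0$ and
\begin{equation}\label{eq:lift}
B=\begin{pmatrix}A^{(R)}\\ I_p\end{pmatrix}.
\end{equation}
Since $B^TB\succeq I$, we have
\begin{equation}\label{eq:kappa}
\kappa(B)\le1+\max_j\|A_j\|^2 .
\end{equation}
For $x\in\R^p$, let $\bar x\in\R^{p_0}$ be obtained by summing $x$ over the copies of each column. Then $A^{(R)}x=A\bar x$ and $\|\bar x\|_0\le\|x\|_0$. A {\em random lift} of $z\in\R^{p_0}$ is a vector $x^*\in\R^p$ obtained by placing each nonzero $z_j$ on one copy of column $j$, chosen uniformly and independently. The next lemma is the usual second-moment bound for sparse Gaussian mixtures.

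\begin{lemma}\label{lem:hide}
Suppose that $z$ has at most $k$ nonzeros, each of absolute value at most $a$, and that $ke^{a^2}\le R/100$. Let $x^*$ be a random lift of $z$, and let $\xi'\sim N(0,I_p)$ be independent of it. Then the total variation distance between $x^*+\xi'$ and $\xi'$ is at most $0.06$.
\end{lemma}
\begin{proof}
Both distributions are products over the $p_0$ groups of copies. On group $j$ they are $P_j=\frac1R\sum_{r}N(z_je_r,I_R)$ and $Q=N(0,I_R)$, and
\[E_Q\big[(dP_j/dQ)^2\big]=\frac1{R^2}\sum_{r,r'}e^{z_j^2\ip{e_r}{e_{r'}}}=1+\frac{e^{z_j^2}-1}{R}.\]
The $\chi^2$ divergence of the products is thus at most $e^{0.01}-1$. The total variation distance is at most half its square root.
\end{proof}

The responses in the top rows of \eqref{eq:lift} depend on $x^*$ only through $z$. So if we can generate those responses, we may fill the bottom rows with pure noise. This changes the probability of any event not involving the choice of lift by at most $0.06$.

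\subsection{Proof of Theorem \ref{thm:np}}

An instance of {\sc Label Cover} is a bipartite multigraph, an alphabet for each side, and a map $\pi_e$ from left labels to right labels for each edge $e$. A labeling satisfies $e=(u,v)$ if $\pi_e$ sends the label of $u$ to the label of $v$.

The PCP theorem and parallel repetition \cite{Raz,Feige} give the following. For every $\eta>0$, it is NP-hard to distinguish instances in which all edges can be satisfied from those in which at most an $\eta$ fraction can, with alphabets of constant size and a biregular graph of constant degrees. We may assume that both sides have $n$ vertices and the same degree $D$. To arrange this, replace each vertex by as many clones as its degree, and join all clones of adjacent vertices by the original constraint. This does not change the optimal fraction.

Take $\eta=1/(256g^2)$ and $k=2n$. Define a matrix $H$ with a column $(w,\alpha)$ for each vertex $w$ and each label $\alpha$ of $w$. It has two kinds of rows.
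\begin{itemize}
\item For each vertex $w$, a row with 1 in every column $(w,\alpha)$.
\item For each edge $e=(u,v)$ and right label $\beta$, a row with $1/\sqrt D$ in every column $(u,\alpha)$ with $\pi_e(\alpha)=\beta$, and $-1/\sqrt D$ in column $(v,\beta)$.
\end{itemize}
All other entries are zero, so every column has squared length 2. Let $t$ be the vector that is 1 on the vertex rows and 0 on the edge rows. The indicator vector $z^*$ of a labeling that satisfies every edge has $k$ nonzeros, and $Hz^*=t$.

\begin{lemma}\label{lem:sound}
If no labeling satisfies more than an $\eta$ fraction of the edges, then $\|Hz-t\|^2\ge k/(64g)$ for every $z$ with $\|z\|_0\le gk$.
\end{lemma}
\begin{proof}
Let $L_w=\{\alpha:z_{w,\alpha}\ne0\}$, and call $w$ {\em light} if $|L_w|\le8g$. At most $n/4$ vertices are not light, so at least $3/4$ of the edges have two light endpoints. Call such an edge $e=(u,v)$ {\em separated} if $\pi_e(L_u)\cap L_v=\emptyset$.

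Give each vertex $w$ with $L_w\neq\emptyset$ a uniformly random label from $L_w$. An edge with light endpoints that is not separated is satisfied with probability at least $1/(8g)^2$. Such edges therefore make up at most a $64g^2\eta=1/4$ fraction of all edges, and at least half of the edges are separated.

Let $X_u=\sum_\alpha z_{u,\alpha}$. If $e=(u,v)$ is separated, consider the entries of $Hz$ in the rows $(e,\beta)$ with $\beta\in\pi_e(L_u)$. There are at most $8g$ of them, they receive no contribution from $v$, and they sum to $X_u/\sqrt D$. Their squares thus sum to at least $X_u^2/(8gD)$.

Let $\phi_u$ be the fraction of the edges at the left vertex $u$ that are separated, so that $\sum_u\phi_u\ge n/2$. For $0\le b\le1$ we have $(X-1)^2+bX^2\ge b/(1+b)\ge b/2$ for all $X$. Hence
\[\|Hz-t\|^2\ge\sum_u\Big[(X_u-1)^2+\frac{\phi_uX_u^2}{8g}\Big]\ge\sum_u\frac{\phi_u}{16g}\ge\frac{k}{64g}.\qedhere\]
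\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:np}]
Let $p_0\ge k$ be the number of columns of $H$, and set
\[M=\big\lfloor\sqrt{(\kappa-1)/2}\big\rfloor,\qquad R=(100p_0)^2,\qquad a=\big\lfloor\sqrt{(\ln R)/2}\big\rfloor .\]
Let $B$ be the matrix \eqref{eq:lift} for $A=MH$. By \eqref{eq:kappa}, $\kappa(B)\le1+2M^2\le\kappa$. We also have $M^2\ge\kappa/12$ and $ke^{a^2}\le R/100$. Since $p\le R^{3/2}$, we have $a^2\ge(\ln R)/8\ge(\ln p)/12$.

Suppose that an algorithm as in the theorem exists, and let $h=10^{-4}(\kappa/g)\,k\ln p$. Run it, for its polynomial time bound, on $B$, $k$, and
\[y=\begin{pmatrix}Mat\\0\end{pmatrix}+\xi .\]
Accept if it returns a vector $x$ with $\|x\|_0\le gk$ and $\|MH\bar x-Mat\|^2\le h$.

If every edge can be satisfied, let $x^*$ be a random lift of $az^*$. On the input $Bx^*+\xi$, the algorithm has error at most $h$ with probability at least $0.9$. The quantity we test is the part of that error in the top rows. By Lemma \ref{lem:hide}, we accept $y$ with probability at least $0.84$.

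If at most an $\eta$ fraction of the edges can be satisfied, apply Lemma \ref{lem:sound} to $\bar x/a$. Every $x$ with $\|x\|_0\le gk$ satisfies
\[\|MH\bar x-Mat\|^2\ge\frac{M^2a^2k}{64g}\ge\frac{\kappa k\ln p}{9216\,g}>h,\]
so we never accept. Hence $\mathrm{NP}\subseteq\mathrm{BPP}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sqrt}}

We use the following bounds of Laurent and Massart \cite{LM} for a $\chi^2$ variable with $n$ degrees of freedom:
\begin{equation}\label{eq:chi}
\Pr[\chi_n^2\ge n+2\sqrt{nt}+2t]\le e^{-t},\qquad\Pr[\chi_n^2\le n-2\sqrt{nt}]\le e^{-t}.
\end{equation}

Suppose that an algorithm as in the theorem exists. We refute the Negative-Spike Hypothesis for $\eta=\eps$. Set
\[\kappa=3n,\qquad T=\lceil\kappa^C\rceil,\qquad k=T\ell,\qquad R=200k,\qquad p=RT(d-1).\]
All of these are polynomial in $\ell$. Since $n/\ell\ge n^{(1-\eps)/(2-\eps)}\ge n^{1/2-\eps/2}$, for large $\ell$ the promised error satisfies
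\begin{equation}\label{eq:h}
h:=k\kappa^{1/2-\eps}(\ln p)^C\le Tn/5000 .
\end{equation}

\medskip\noindent\textbf{From a sample to a regression problem.}
Fix an index $j\in\{1,\dots,d\}$. Let $X$ be $Z$ without its $j$th column $Z_j$. Draw $G\sim N(0,I_n)$ and put
\[y'=Z_j+G/\sqrt2,\qquad y''=Z_j-G/\sqrt2 .\]
This is the familiar device of splitting a Gaussian observation in two.

\begin{lemma}\label{lem:split}
(a) Suppose that $Z$ is planted with spike $u$, and $u_j\ne0$. Let $z_i=-u_ju_i/2$ for $i\ne j$. Then $y'=Xz+\xi'$ and $y''=Xz+\xi''$, where $\xi'$ and $\xi''$ are standard Gaussian vectors independent of $X$ and of each other.

(b) Suppose that $Z$ is null. Conditioned on $X$ and $y'$, the vector $y''$ has distribution $N(y'/3,\frac43I)$.
\end{lemma}
\begin{proof}
(a) The rows have precision matrix $I+uu^T$, whose $(j,j)$ entry is 2. Hence $Z_j=Xz+\zeta$, where $\zeta\sim N(0,\frac12I)$ is independent of $X$. The vectors $\zeta\pm G/\sqrt2$ are uncorrelated standard Gaussians.

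(b) The pair $(y',y'')$ is independent of $X$. In each coordinate the two variances are $3/2$ and the covariance is $1/2$.
\end{proof}

Let $\mathcal D$ be the distribution of $(X,z,y')$ in case (a), when $u$ is uniform subject to $u_j\ne0$. It does not depend on $j$, and we can sample from it. Each $z$ has $\ell$ nonzeros, all equal to $\pm1/2$.

\medskip\noindent\textbf{The test.}
For each $j$, do the following.
\begin{enumerate}
\item Form $X$, $y'$, and $y''$. Draw $T-1$ independent samples from $\mathcal D$, and insert $(X,y')$ among them at a uniformly random position.
\item Let $A$ be the block-diagonal matrix formed from the $T$ design matrices, and let $B$ be given by \eqref{eq:lift}. Let the top part of $y$ be the concatenation of the $T$ response vectors, and let the bottom part be pure noise.
\item Run the algorithm on $(B,k,y)$ for its time bound, obtaining $x$. (Take $x=0$ if there is no output.) Let $\hat\mu\in\R^n$ be the part of $A\bar x$ in the rows of $X$. Say that $j$ {\em passes} if $\|y''-\hat\mu\|^2\le7n/6$.
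\end{enumerate}
Accept if some $j$ passes.

\medskip\noindent\textbf{The null case.}
The vector $\hat\mu$ is computed from $X$, $y'$, and independent randomness. Condition on all of these. By Lemma \ref{lem:split}(b), $\|y''-\hat\mu\|^2$ is $\frac43$ times a noncentral $\chi^2_n$ variable, and such a variable stochastically dominates a central one. So $j$ passes with probability at most $\Pr[\chi_n^2\le7n/8]\le e^{-n/256}$. We accept with probability at most $de^{-n/256}=o(1)$.

\medskip\noindent\textbf{The planted case.}
Consider the iteration for an index $j$ chosen uniformly from the support of $u$. The $T$ blocks are then independent samples from $\mathcal D$, and the position of the given block is uniform and independent of them. Let $x^*$ be a random lift of the concatenation of their vectors $z$. It has $k$ nonzeros.

First consider the ideal experiment in which the bottom part of $y$ is $x^*$ plus noise. Then $y$ is $Bx^*$ plus standard Gaussian noise independent of $(B,x^*)$. By \eqref{eq:chi} and a union bound, with probability $1-o(1)$ every column of $A$ has squared length at most $2n$. In that case $\kappa(B)\le\kappa$ by \eqref{eq:kappa}. So the error is at most $h$ with probability at least $0.9-o(1)$.

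When the error is at most $h$, at most $T/20$ blocks have error above $20h/T$. The position of the given block is independent of the algorithm's input. By \eqref{eq:h}, with probability at least $0.85-o(1)$ we therefore have $\|\hat\mu-Xz\|^2\le n/250$. Also, $\|\xi''\|^2\le1.01n$ with probability $1-o(1)$. When both bounds hold,
\[\|y''-\hat\mu\|\le\big(\sqrt{1.01}+\sqrt{1/250}\big)\sqrt n<\sqrt{7n/6},\]
and $j$ passes.

Finally, $ke^{1/4}\le R/100$. Apply Lemma \ref{lem:hide} conditionally on the blocks and on $y''$. It shows that in the actual experiment $j$ passes with probability at least $0.79-o(1)$. The test runs in polynomial time, which contradicts the hypothesis. Since $k\ge T\ge\kappa^C$, the last sentence of the theorem follows as well. \qed

\section{The Random-Design Problem}\label{sec:random}

\subsection{Motivation and Prior Work}

In the random-design problem, one receives independent samples $(X,Y)$ with
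\[X\sim N(0,\Sigma),\qquad Y=\ip{x^*}{X}+N(0,\sigma^2),\]
where the noise is independent of $X$. We normalize $\Sigma$ to have unit diagonal and assume that it is invertible. The goal is to make $\|\hat x-x^*\|_\Sigma^2=(\hat x-x^*)^T\Sigma(\hat x-x^*)$ small using few samples. Write
\[\Theta=\Sigma^{-1},\qquad\kappa=1/\lambda_{\min}(\Sigma),\qquad V=\sum_{i\in S}\sqrt{\Theta_{ii}}\le k\sqrt\kappa .\]

The LASSO needs about $\kappa k\log p$ samples. Kelner, Koehler, Meka, and Rohatgi \cite{KKMR23} point out that efficient algorithms have had sample complexity linear in some version of the condition number. They improve on this, for known $\Sigma$, when there are few outlying eigenvalues or when the running time may be exponential in $k$. The next theorem holds for every $\Sigma$ and runs in polynomial time.

\begin{theorem}\label{thm:random}
Suppose that we know $\Sigma$, $\sigma$, and bounds $\bar V\ge\max(V,1)$ and $b_0\ge\|x^*\|_\Sigma^2$. Let $J\ge1$ be an integer, let $t=\ln(8pJ/\delta)$, and let $n\ge256\bar Vt$. There is a polynomial-time algorithm that uses $Jn$ samples and, with probability at least $1-\delta$, outputs $\hat x$ with
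\[\|\hat x-x^*\|_\Sigma^2\le\frac{256\,\sigma^2\bar Vt}{n}+2^{-J}b_0 .\]
\end{theorem}

When $\Sigma$ is unknown, the same dependence on $V$ is available for the in-sample error once there are enough samples.

\begin{corollary}\label{cor:unknown}
There are absolute constants $C',c>0$ such that the following holds. Suppose that $k$ and $\sigma>0$ are known, and that $n\ge C'k^2\max_{i\in S}\Theta_{ii}\ln p$. Let $\mathbf X$ be the $n\times p$ matrix of covariates. With probability at least $1-\delta-C'e^{-cn}$, the algorithm of Theorem \ref{thm:general} outputs $\hat x$ with
\[\tfrac1n\|\mathbf X(\hat x-x^*)\|^2\le256\,\sigma^2\tau^2V/n .\]
\end{corollary}

Under the Negative-Spike Hypothesis, the factor $k^2$ in the number of samples cannot be replaced by $k^{2-\eta}$. Indeed, the regression problems in Lemma \ref{lem:split}(a) have bounded $\Theta_{ii}$, and they are the hard instances of \cite{BDT,KKMR24}.

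\subsection{Proofs of Theorem \ref{thm:random} and Corollary \ref{cor:unknown}}

\begin{proof}[Proof of Theorem \ref{thm:random}]
We describe one round. It starts from a vector $w$ and a bound $b\ge\|w-x^*\|_\Sigma^2$; initially $w=0$ and $b=b_0$. Draw $n$ fresh samples, let $\rho_l=Y_l-\ip{w}{X_l}$, and set
\[\tilde x=w+\Theta\cdot\frac1n\sum_{l=1}^n\rho_lX_l .\]
Since $E[\rho_lX_l]=\Sigma(x^*-w)$, we have $\tilde x=x^*+\Theta\zeta$, where $\zeta=\frac1n\sum_l(\rho_lX_l-E[\rho_lX_l])$.

Fix a vector $a$ with $a^T\Sigma a=1$, and let $\nu^2\le\sigma^2+b$ be the variance of $\rho_l$. (If $\nu=0$ then $\zeta=0$.) The variables $P=\ip{a}{X_l}$ and $Q=\rho_l/\nu$ are jointly Gaussian with unit variances. We have $PQ=\frac14[(P+Q)^2-(P-Q)^2]$, and the variances of $P+Q$ and $P-Q$ sum to 4. Since $t\le n$, applying \eqref{eq:chi} to each square shows that, with probability at least $1-4e^{-t}$,
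\[|\ip a\zeta|\le\tau':=4\sqrt{(\sigma^2+b)t/n}.\]
Use this for the $2p$ vectors $a=e_i$ and $a=\Theta e_i/\sqrt{\Theta_{ii}}$. With probability at least $1-\delta/J$, the vector $x^*$ satisfies the constraints
\[\|\Sigma(x-\tilde x)\|_\infty\le\tau',\qquad|x_i-\tilde x_i|\le\tau'\sqrt{\Theta_{ii}}\quad(1\le i\le p).\]
Let $w'$ minimize $\|x\|_1$ subject to these constraints, and let $v=w'-x^*$. As in Theorem \ref{thm:warm}, $\|\Sigma v\|_\infty\le2\tau'$ and $\|v\|_1\le2\|v_S\|_1\le4\tau'V$. Hence
\[\|v\|_\Sigma^2\le8\tau'^2V\le\alpha(\sigma^2+b),\qquad\text{where }\alpha=128\bar Vt/n\le1/2 .\]
The next round starts from $w'$ with the bound $\alpha(\sigma^2+b)$. After $J$ rounds the bound is at most $2\alpha\sigma^2+2^{-J}b_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unknown}]
Raskutti, Wainwright, and Yu \cite[Theorem 1]{RWY} prove that there are absolute constants $c,c'>0$ such that, with probability at least $1-c'e^{-cn}$,
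\[\|\mathbf Xv\|/\sqrt n\ge\tfrac14\|v\|_\Sigma-9\sqrt{(\ln p)/n}\,\|v\|_1\qquad\text{for all }v .\]
Let $B=\mathbf X/(2\sqrt n)$. By \eqref{eq:chi}, its columns all have length at most 1, except with probability $pe^{-n/2}$.

Each vector in the minimization \eqref{eq:d} has the form $Bv$ with $v_i=1$ and $\|v\|_1\le5k$. By the Cauchy--Schwarz inequality, $1=v_i\le\sqrt{\Theta_{ii}}\,\|v\|_\Sigma$. For $i\in S$ and $C'\ge360^2$, it follows that
\[d_i\ge\frac12\Big(\frac1{4\sqrt{\Theta_{ii}}}-45k\sqrt{\frac{\ln p}n}\Big)\ge\frac1{16\sqrt{\Theta_{ii}}}.\]
Apply Theorem \ref{thm:general} to $B$ and the responses divided by $\sigma$, and rescale its output.
\end{proof}

\appendix
\section{A Bad Example for the LASSO and the Dantzig Selector}

This example shows that the second constraint in \eqref{eq:lp1} changes the estimator and not only its analysis. Examples built from nearly parallel pairs of columns are well known; see \cite{ZWJ17}.

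Let $\kappa\ge1$ and $\gamma^2=1/(2\kappa)$, and let $p=k$ be even. Take $B$ to be block diagonal, with $k/2$ blocks equal to
\[\begin{pmatrix}\sqrt{1-\gamma^2}&\sqrt{1-\gamma^2}\\ \gamma&-\gamma\end{pmatrix}.\]
The columns have unit length and $\kappa(B)=\kappa$.

Consider the Dantzig selector with threshold $\lambda\ge2\sqrt{2\ln(2p/\delta)}$, and the LASSO with objective $\frac12\|y-Bx\|^2+\lambda\|x\|_1$. Both output zero whenever $\|B^Ty\|_\infty\le\lambda$. Let $x^*$ equal $(\kappa\lambda/2)(1,-1)$ on each block. Then $\|B^TBx^*\|_\infty=\lambda/2$, and $\|B^T\xi\|_\infty\le\lambda/2$ with probability at least $1-\delta$.

In that event both estimators output zero, and their error is $\|Bx^*\|^2=k\kappa\lambda^2/4$. On the same input, the linear program \eqref{eq:lp1} has error at most $8\tau^2k\sqrt\kappa$ with probability at least $1-\delta$.

\end{document}
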